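# Density of Products of Waves and the Linearized Lorentzian Calderón Problem with Local Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the wave equation on a real-analytic Lorentzian manifold of dimension $n\ge3$ with timelike boundary. Sources and measurements are confined to an arbitrary open subset $\Gamma$ of the boundary. We prove that, in the timelike envelope of $\Gamma$, the linearized Dirichlet-to-Neumann map determines every bounded time-dependent perturbation of the potential. It also determines every smooth perturbation of the metric, up to an infinitesimal diffeomorphism. Only the background is analytic, and no convexity, curvature or non-trapping condition is imposed. For a product metric the envelope is the whole causal diamond, which is optimal. The same argument gives density of products of solutions for analytic sub-Laplacians.

## 1. Introduction

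Calderón [7] asked whether a conductivity is determined by boundary measurements, and he solved the linearized problem at a constant conductivity. The Lorentzian Calderón problem is the same question for a wave equation whose coefficients depend on time. We solve its linearization at an analytic background when only an arbitrarily small part of the boundary is accessible.

Let $M_0$ be a compact connected domain with smooth non-empty boundary in an analytic manifold $N_0$. Put $M=\mathbb R\times M_0$ and assume $n=\dim M\ge3$. Let $g$ be an analytic metric of signature $(-,+,\dots,+)$ defined near $M$, such that the slices $\{t=\mathrm{const}\}$ are spacelike and $\partial M$ is timelike. Let
$$P=\Box_g+Q,\qquad \Box_g=|g|^{-1/2}\partial_j|g|^{1/2}g^{jk}\partial_k,$$
where $Q$ has order at most one and analytic coefficients near $M$. We write $P^t$ for the transpose of $P$.

For $f\in C_c^\infty(\partial M)$, let $Kf$ be the solution of $Pu=0$ with boundary value $f$ that vanishes for $t\ll0$. Let $K'f$ be the solution of $P^tv=0$ with boundary value $f$ that vanishes for $t\gg0$. For a non-empty open set $\Gamma\subset\partial M$, the local Dirichlet-to-Neumann map is
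$$\Lambda^\Gamma f=\partial_\nu Kf|_\Gamma,\qquad f\in C_c^\infty(\Gamma),$$
where $\nu$ is the outer unit normal.

For time-independent coefficients, the boundary control method [4, 16] and Tataru's unique continuation theorem [31] solve the inverse problem with local data. Eskin [11, 12] extended this to unknown coefficients that are analytic in time. For smooth time dependence, the required unique continuation is false [2].

The known results for such coefficients use much more of the boundary. In Minkowski space, a time-dependent potential is determined by full data [23, 26]. It is also determined by data on roughly half of the boundary together with initial and final data [17]. On curved spacetimes there are full data results under curvature bounds [1], for separable speeds [8], and when one of the two metrics is close to the Minkowski metric [20]. The data also determine light ray transforms [28]. These have been inverted under geometric conditions, such as a convex foliation, on analytic and stationary spacetimes [13, 27]. Light rays give no such information when none of them joins $\Gamma$ to itself, as happens for a flat patch observed for a short time.

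Replace $P$ by $P+sq$ with $q\in L^\infty(M)$. By Green's formula, the derivative of $\Lambda^\Gamma$ at $s=0$ is given by
$$\langle\dot\Lambda_q^\Gamma f,f'\rangle=-\int_M q\,Kf\,K'f'\,dV_g,\qquad f,f'\in C_c^\infty(\Gamma).$$
The *linearized problem with local data* asks where $\dot\Lambda^\Gamma_q=0$ forces $q=0$. Its elliptic counterpart was solved in Euclidean domains in [10], and recently on analytic manifolds by Busch, Liimatainen and Uhlmann [6]. To our knowledge, the hyperbolic problem was open even for the Minkowski metric.

Finite speed of propagation limits the region that can be recovered, even from full data on an infinite cylinder [21]. The following region is modeled on the envelopes of [29, 30]. Consider smooth families $(\gamma_s)_{s\in[0,1]}$ of compact timelike curves in $M^{\rm int}\cup\Gamma$, all with endpoints in $\Gamma$, such that $\gamma_0\subset\Gamma$. The *timelike envelope* $\mathcal E(\Gamma)$ is the union of the curves $\gamma_1$ over all such families.

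**Theorem 1.1.** *If $q\in L^\infty(M)$ and $\dot\Lambda_q^\Gamma=0$, then $q=0$ a.e. in a neighborhood of $\mathcal E(\Gamma)$ in $M$. In particular, the products $Kf\,K'f'$ with $f,f'\in C_c^\infty(\Gamma)$ span a dense subspace of $L^1(D)$ for every measurable $D\subset\mathcal E(\Gamma)$.*

Let $\Gamma_0\subset\partial M_0$ be any non-empty open set. The following two examples are verified in Appendix A.3.

**(a)** If $g=-dt^2+g_0$ with $g_0$ independent of $t$, and $\Gamma=(0,T)\times\Gamma_0$, then $\mathcal E(\Gamma)$ contains all interior points of the causal diamond
$$\{(t,y):\operatorname{dist}_{g_0}(y,\Gamma_0)<\min(t,T-t)\}.$$
Every product $Kf\,K'f'$ vanishes outside this set, so Theorem 1.1 is optimal here.

**(b)** Suppose that, for some Riemannian metric $g_0$ on $M_0$, the vector $\partial_t+w$ is $g$-timelike at every point of $M$ whenever $|w|_{g_0}\le1$. If $\Gamma=\mathbb R\times\Gamma_0$, then $\mathcal E(\Gamma)\supset M^{\rm int}$. This covers, for instance, $g=-dt^2+g_t$ with $g_t$ uniformly bounded.

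We turn to perturbations of the metric, taking $P=\Box_g$. Let $h$ be a smooth symmetric 2-tensor on $M$, and define
$$S(u,v)=\tfrac12\big(du\otimes dv+dv\otimes du-g(du,dv)\,g\big).$$
In weak form, the Dirichlet-to-Neumann map is $\langle\Lambda^\Gamma f,f'\rangle=\int_M g(dKf,dK'f')\,dV_g$. Its derivative along $g+sh$ is
$$\langle\dot\Lambda^\Gamma_hf,f'\rangle=-\int_M h^{jk}S_{jk}(Kf,K'f')\,dV_g .$$

**Theorem 1.2.** *If $\dot\Lambda_h^\Gamma=0$, then on a neighborhood of $\mathcal E(\Gamma)$ in $M$ we have $h=\mathcal L_Xg$, where $X$ is a smooth vector field vanishing on $\Gamma$.*

When the envelope fills the manifold, the kernel is exactly the expected gauge.

**Theorem 1.3.** *Assume $\mathcal E(\Gamma)\supset M^{\rm int}$. Then $\dot\Lambda_h^\Gamma=0$ if and only if $h=\mathcal L_Xg$ for a smooth vector field $X$ on $M$ that vanishes on $\Gamma$ and is tangent to $\partial M$.*

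These theorems concern the linearized problem, with the potential and the metric perturbed separately. We do not solve the nonlinear problem, for which we obtain only the following consequence.

**Corollary 1.4.** *Let $q_1,q_2\in L^\infty(M)$ differ on a subset of $\mathcal E(\Gamma)$ of positive measure. Then $P+zq_1$ and $P+zq_2$ have different local Dirichlet-to-Neumann maps for all $z\in\mathbb C$ outside a discrete set.*

Our local argument uses neither hyperbolicity nor ellipticity. It therefore applies to sub-Laplacians, where unique continuation also fails for smooth potentials [3]. For boundary determination on the Heisenberg group, see [9].

**Theorem 1.5.** *Let $\Omega\subset\mathbb R^n$ be a bounded domain. Let $X_1,\dots,X_k$ be real analytic vector fields on $\Omega$ that satisfy Hörmander's bracket condition and span at least two dimensions at every point. Let $G$ be the resolvent, at a real point outside the spectrum, of the Dirichlet realization of $-\sum X_j^*X_j$. For every non-empty open $U\subset\Omega$, the products $Gf\,Gf'$ with $f,f'\in C_c^\infty(U)$ span a dense subspace of $L^1(\Omega)$.*

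#### Sketch of the proof of Theorem 1.1

The strategy is that of [6], which builds on [10, 25]. One tests $q$ against analytic WKB solutions that decay exponentially away from a hypersurface, deduces that $q$ vanishes near the hypersurface, and then moves the hypersurface. A wave operator has such solutions at every *timelike* hypersurface. They are the evanescent waves of the elliptic region, which is used for boundary determination in [8, 12].

Our local step is different. In [6], products of solutions define a Fourier integral operator. This is inverted, and the watermelon and microlocal Holmgren theorems are then applied. We instead construct one function $W(x,y)$ that solves the equation in each variable and equals $f(x)e^{-2\lambda\varphi(x)}$ on the diagonal, up to exponentially small errors. Here $f$ is an arbitrary polynomial. It then suffices to invert a one-dimensional Laplace transform. The construction can prescribe several bilinear expressions at once, which is what metric perturbations require.

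To move the hypersurface, we continue a two-point kernel in each variable by Holmgren's theorem, much as Green's functions are continued in [18]. This is dual to the Runge approximation in [6]. We use nothing from the announced solution [22] of the smooth elliptic problem.

#### Outline of the paper

Section 2 constructs $W$ and states the main local result, Theorem 2.3. Section 3 proves it and deduces the results on potentials. Section 4 treats metrics. The appendix contains a lemma on Laplace transforms, the reduction to interior sources, and the geometry of envelopes.

### 1.1 Notation and definitions

Let $Z$ be an analytic manifold with a positive analytic density, which we use to define transposes and to identify functions with distributions. For $F\in\mathcal D'(Z\times Z)$ we write $F(f,f')=\langle F,f\otimes f'\rangle$. Principal symbols are formed by replacing $\partial_j$ with $\xi_j$. Greek indices run from $1$ to $n-1$.

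In Sections 2, 3.1 and 3.2, $P$ is any second order operator on $Z$ with analytic coefficients. We assume that its principal symbol $p$ is a real quadratic form with at least two positive eigenvalues at every point.

**Definition 1.6.** An open set $O\subset Z$ is *saturated* if it contains every point $x_0$ with the following property: there is a smooth real function $\rho$ with $\rho(x_0)=0$ and $p(x_0,d\rho)>0$ such that $\{\rho<0\}\subset O$ near $x_0$.

Given any open $O$ and such a point $x_0$, we introduce *adapted coordinates* centered at $x_0$. First replace $\rho$ by its second order Taylor polynomial plus $|x-x_0|^2$, so that it is analytic. Solve $p(x,dx_n)=1$ with $x_n=0$ on $\{\rho=0\}$, choosing $x_n$ to have the sign of $\rho$. Extend analytic coordinates $x'$ on this hypersurface so that they are constant along the vector field $\partial_\xi p(x,dx_n)$. On a small cube $V$ centered at $0$ we then have
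$$p(x,\xi)=\xi_n^2+r(x,\xi'),\qquad V_-:=V\cap\{x_n<0\}\subset O .$$
By the assumption on $p$, the set
$$\Theta=\{\omega\in\mathbb R^{n-1}:r(0,\omega)=1\}$$
is non-empty. For $\omega\in\Theta$, the covectors $\xi^\pm=(\pm i\omega,1)$ satisfy $p(0,\xi^\pm)=0$.

## 2. Local solution constructions

We work in adapted coordinates and extend all coefficients holomorphically. For a constant $\mu>0$, put
$$\varphi(x)=x_n+|x'|^2-\mu x_n^2,\qquad |x'|^2=x_1^2+\dots+x_{n-1}^2.$$

**Lemma 2.1.** *Let $\omega\in\Theta$ and let $\mu$ be sufficiently large. There is a function $\Phi$, holomorphic near $0\in\mathbb C^{2n}$, such that*

1. *$p(x,\partial_x\Phi)=p(y,\partial_y\Phi)=0$ and $d\Phi(0)=(\xi^+,\xi^-)$;*
2. *$\Phi(x,x)=2\varphi(x)$;*
3. *$\operatorname{Re}\Phi(x,y)\ge\varphi(x)+\varphi(y)-C|x|^3-C|y|^3$ for real $x,y$ near $0$.*

*Moreover, there is a linear subspace $Y\subset\mathbb C^{2n}$ of codimension two that contains the diagonal and is complementary to the span of $(\ell,0)$ and $(0,\bar\ell)$, where $\ell=\partial_\xi p(0,\xi^+)$.*

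*Proof.* We have $\operatorname{Re}\ell=2e_n$, while $\operatorname{Im}\ell=(\partial_{\xi'}r(0,\omega),0)\ne0$. Hence there are linear coordinates $(\zeta,w)\in\mathbb C\times\mathbb R^{n-2}$ on $\mathbb R^n$ in which $\ell\cdot\partial=\partial_{\bar\zeta}$.

Choose a quadratic form $Q_0$ such that $-\partial_{\bar\zeta}Q_0$ is the linear part of $p(x,\xi^+)$. Then $\phi_0=\xi^+\cdot x+Q_0$ satisfies $p(x,d\phi_0)=O(|x|^2)$. The function $\varphi-\operatorname{Re}\phi_0$ is a real quadratic form, so
$$\varphi-\operatorname{Re}\phi_0=\operatorname{Re}Q_1(\zeta,w)+b|\zeta|^2,$$
where $Q_1$ is a complex quadratic form in $(\zeta,w)$ and $b$ is real. Applying $\partial_\zeta\partial_{\bar\zeta}$ gives $b=b_0-8\mu$, with $b_0$ independent of $\mu$. We take $\mu$ so large that $b\le0$.

Put $\phi=\phi_0+Q_1$. Regard $\phi$ and $\zeta$ as polynomials in $x$, and let a star denote conjugation of the coefficients. Define
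$$\Psi(x,y)=\phi(x)+\phi^*(y)+2b\,\zeta(x)\zeta^*(y).$$
Since $\partial_{\bar\zeta}$ annihilates $Q_1$ and $\zeta$, and $p$ is real, $\Psi$ solves both equations in 1 up to $O(|x|^2+|y|^2)$. Also $\Psi(x,x)=2\varphi(x)$, and for real $x,y$,
$$\operatorname{Re}\Psi(x,y)=\varphi(x)+\varphi(y)-b|\zeta(x)-\zeta(y)|^2\ge\varphi(x)+\varphi(y).\tag{2.1}$$

The subspace $Y=\{\zeta(x)=\zeta(y),\ \zeta^*(x)=\zeta^*(y)\}$ has the stated properties. The functions $p(x,\xi)$ and $p(y,\eta)$ Poisson commute, and at $(0,0;\xi^+,\xi^-)$ their Hamilton fields project to $(\ell,0)$ and $(0,\bar\ell)$. By the implicit function theorem, each point of $Y$ near $0$ carries exactly one covector near $(\xi^+,\xi^-)$ that restricts to $d(\Psi|_Y)$ and at which both functions vanish.

These covectors form an isotropic manifold of dimension $2n-2$. Its flow-out under the two commuting Hamilton fields is Lagrangian, lies in both characteristic sets, and projects biholomorphically to a neighborhood of $0$. It is therefore the graph of $d\Phi$, where $\Phi|_Y=\Psi|_Y$. This gives 1 and 2.

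The difference $\Phi-\Psi$ vanishes to second order at $0$. Its quadratic part vanishes on $Y$ and is annihilated by $\ell\cdot\partial_x$ and $\bar\ell\cdot\partial_y$, so it is zero. Now 3 follows from (2.1). ∎

Let $B_1,\dots,B_N$ be differential operators in $(x,y)$ with analytic coefficients and of order $m\le2$. Denote their principal symbols by $\beta_l(x,y;\xi,\eta)$, and write $B_l(u,v)(x)=(B_l(u\otimes v))(x,x)$. We call the family *independent* if the functions
$$\Theta\ni\omega\mapsto\beta_l(0,0;\xi^+,\xi^-),\qquad l=1,\dots,N,$$
are linearly independent.

**Proposition 2.2.** *Let $B_1,\dots,B_N$ be independent. There are $\mu,\varepsilon>0$, a complex neighborhood $\mathcal U$ of $0$, and phases $\Phi_1,\dots,\Phi_N$ as in Lemma 2.1 with the following property. For all polynomials $f_1,\dots,f_N$ and all large $\lambda$, there is a function $W=\sum_je^{-\lambda\Phi_j}A_j$ with $A_j=O(1)$ such that*
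$$P_xW=\sum_je^{-\lambda\Phi_j}O(e^{-\varepsilon\lambda}),\qquad P^t_yW=\sum_je^{-\lambda\Phi_j}O(e^{-\varepsilon\lambda}),\tag{2.2}$$
$$(B_lW)(x,x)=(-\lambda)^me^{-2\lambda\varphi(x)}\big(f_l(x)+O(e^{-\varepsilon\lambda})\big).\tag{2.3}$$
*Each $O$-term is holomorphic on $\mathcal U$, or on its diagonal, and satisfies the indicated bound uniformly there. Only the implied constants depend on the $f_l$.*

*Proof.* Choose $\omega_1,\dots,\omega_N\in\Theta$ such that the matrix $\beta_l(0,0;\xi_j^+,\xi_j^-)$ is invertible. Apply Lemma 2.1 to each $\omega_j$ with a common $\mu$.

**Transport equations.** Fix $j$ and suppress it from the notation. Write $P_1=P_x$ and $P_2=P_y^t$. By the eikonal equations,
$$e^{\lambda\Phi}P_ie^{-\lambda\Phi}=-\lambda(L_i+c_i)+P_i,\qquad i=1,2,$$
where $L_1,L_2$ are vector fields equal to $(\ell,0),(0,\bar\ell)$ at the origin. These two operators commute for all $\lambda$. The coefficient of $\lambda^2$ in their commutator gives $[L_1,L_2]=0$ and $L_1c_2=L_2c_1$.

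Hence there are holomorphic coordinates $(s,\sigma,z)\in\mathbb C^2\times\mathbb C^{n-2}\times\mathbb C^n$ in which $L_i=\partial_{s_i}$ and $Y=\{s=0\}$. We arrange that the diagonal is $\{s=0,\sigma=0\}$, with $z=x$ on it. There is also a non-vanishing holomorphic function $E$ with $(L_i+c_i)E=0$ and $E|_Y=1$. With $R_i=E^{-1}P_iE$, we have
$$P_i(e^{-\lambda\Phi}Ea)=e^{-\lambda\Phi}E\,(-\lambda\partial_{s_i}+R_i)a.$$
The other two coefficients of the commutator give
$$\partial_{s_1}R_2-\partial_{s_2}R_1=R_2\partial_{s_1}-R_1\partial_{s_2},\qquad R_1R_2=R_2R_1.\tag{2.4}$$

We seek $a\sim\sum_{k\ge0}\lambda^{-k}a_k$ with $\partial_{s_i}a_k=R_ia_{k-1}$, where $a_k=0$ for $k<0$. If these equations hold for $a_{k-1}$, then (2.4) gives
$$\partial_{s_1}R_2a_{k-1}-\partial_{s_2}R_1a_{k-1}=(R_2R_1-R_1R_2)a_{k-2}=0.$$
So, for any holomorphic $b_k$, the equations for $a_k$ are solved by
$$a_k(s,\sigma,z)=b_k(z)+\int_0^1\sum_{i=1}^2s_i\,(R_ia_{k-1})(\tau s,\sigma,z)\,d\tau.\tag{2.5}$$

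**The diagonal.** Restore the index $j$ and write
$$e^{\lambda\Phi_j}B_l(e^{-\lambda\Phi_j}E_ja)=(-\lambda)^m\sum_{i=0}^m\lambda^{-i}B^j_{l,i}a,$$
where $B^j_{l,i}$ has order at most $i$. On the diagonal, the functions $B^j_{l,0}$ form a matrix $\mathcal M_{lj}(z)$ that is invertible near $0$. All the phases equal $2\varphi$ there. Thus (2.3) holds as a formal series if we define $b_k^j$ recursively by
$$\sum_j\mathcal M_{lj}(z)b_k^j(z)=\delta_{k0}f_l(z)-\sum_j\sum_{i=1}^m(B^j_{l,i}a^j_{k-i})(0,0,z).\tag{2.6}$$

**Estimates.** We use nested neighborhoods, as in [24, §9]. Let $|\cdot|_1$ be the $\ell^1$ norm, and put $d=R-|(s,\sigma,z)|_1$. Fix $R\le1$ so small that all coefficients, and $\mathcal M^{-1}$, are holomorphic and bounded on $\{d>0\}$ for each $j$. Define $\|a\|_k=\sup_{d>0}d^k|a|$.

Cauchy's inequality on discs of radius $d/(k+1)$ gives $\|\partial a\|_{k+1}\le e(k+1)\|a\|_k$ for each coordinate derivative. Put $\alpha_k=\max_j\|a_k^j\|_k$. For $k\ge1$ we obtain $|R_ia_{k-1}|\le Ck^2\alpha_{k-1}d^{-k-1}$. Since
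$$\int_0^1|s|_1\big(d+(1-\tau)|s|_1\big)^{-k-1}d\tau\le k^{-1}d^{-k},$$
the integral in (2.5) is at most $Ck\alpha_{k-1}d^{-k}$. By (2.6) and $R-|z|_1\ge d$, we also have
$$|b_k^j|\le C(k\alpha_{k-1}+k^2\alpha_{k-2})d^{-k}.$$
Therefore $\alpha_k\le C(k\alpha_{k-1}+k^2\alpha_{k-2})$. By induction, $\alpha_k\le\alpha_0C_1^kk!$, where $C_1$ does not depend on the $f_l$.

Put $\varepsilon=R/(2eC_1)$ and $k_\lambda=\lfloor\varepsilon\lambda\rfloor$. On $\{d>R/2\}$ we have $\lambda^{-k}|a_k^j|\le\alpha_0e^{-k}$ for $k\le k_\lambda$. Define
$$A_j=E_j\sum_{k\le k_\lambda}\lambda^{-k}a_k^j.$$
The errors in (2.2) and (2.3) involve at most two derivatives of $\lambda^{-k}a_k^j$ with $k\in\{k_\lambda-1,k_\lambda\}$. By Cauchy's inequalities, they are $O(e^{-\varepsilon\lambda})$ on a fixed smaller neighborhood. ∎

We can now state the main local result.

**Theorem 2.3.** *Let $B_1,\dots,B_N$ be independent, and let $q_1,\dots,q_N\in\mathcal D'(V)$ be supported in $\{x_n\ge0\}$. Suppose that $F\in\mathcal D'(V\times V)$ vanishes on $V_-\times V_-$ and satisfies*
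$$F(Pu,P^tv)=\sum_l\langle q_l,B_l(u,v)\rangle,\qquad u,v\in C_c^\infty(V).\tag{2.7}$$
*Then every $q_l$ vanishes near $0$.*

## 3. Local injectivity

### 3.1 Proof of Theorem 2.3

Tensor products span a dense subspace of $C_c^\infty(V\times V)$, so (2.7) extends to
$$\langle F,P_xP_y^tH\rangle=\sum_l\langle q_l,(B_lH)(x,x)\rangle,\qquad H\in C_c^\infty(V\times V).\tag{3.1}$$
Let $W$ be given by Proposition 2.2. For small real $x$ we have $\varphi(x)\ge2\min(x_n,0)+|x|^2$. By Lemma 2.1, we may fix a small $\varrho>0$ such that, for all $j$ and all real $|x|,|y|\le\varrho$,
$$\operatorname{Re}\Phi_j(x,y)\ge2\min(x_n,0)+2\min(y_n,0)+\tfrac12(|x|^2+|y|^2).\tag{3.2}$$
Fix $\delta>0$ with $8\delta\le\min(\varepsilon,\varrho^2/8)$. Neither $\varrho$ nor $\delta$ depends on the polynomials $f_l$.

Let $\chi=\chi_0(x)\theta(x_n)$, where $\chi_0\in C_c^\infty(\{|x|<\varrho\})$ equals $1$ for $|x|\le\varrho/2$. The smooth function $\theta$ equals $1$ on $[-\delta/2,\infty)$ and $0$ on $(-\infty,-\delta]$. We apply (3.1) to $H=\chi(x)\chi(y)W$.

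Call a function *negligible* if each of its derivatives is $O(e^{-3\delta\lambda})$. On the set $\{|x|,|y|\le\varrho,\ x_n,y_n\ge-\delta\}$, (3.2) gives $\operatorname{Re}\Phi_j\ge-4\delta$. It gives $\operatorname{Re}\Phi_j\ge4\delta$ if, in addition, $|x|\ge\varrho/2$ or $|y|\ge\varrho/2$. Consequently, all terms containing an error from (2.2) or (2.3) are negligible, and so are all terms in which $\chi_0$ is differentiated.

Modulo negligible terms, we thus have
$$P_xP^t_yH=\chi_0(x)\chi_0(y)\,[P_x,\theta(x_n)]\,[P^t_y,\theta(y_n)]\,W.$$
This function is compactly supported in $V_-\times V_-$, where $F=0$. So the left side of (3.1) is $O(e^{-3\delta\lambda})$.

On the right side, derivatives of $\theta$ vanish near $\operatorname{supp}q_l$. Take $f_l=f$ for one index $l$, and let the other polynomials be zero. By (2.3),
$$\langle\chi^2q_l,fe^{-2\lambda\varphi}\rangle=O(e^{-3\delta\lambda})\quad\text{for every polynomial }f.$$
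The left side is the Laplace transform of the push-forward of $f\chi^2q_l$ under $2\varphi$. By Lemma A.1, this push-forward is supported in $[3\delta,\infty)$. Hence, for every $\psi\in C_c^\infty((-\infty,3\delta))$, the compactly supported distribution $\psi(2\varphi)\chi^2q_l$ annihilates all polynomials, and so it is zero. Since $\varphi(0)=0$ and $\chi=1$ near $0$, the proof is complete. ∎

### 3.2 Moving the hypersurface

Holmgren's theorem [14, Thm. 8.6.5] states that a distribution solving an analytic equation, and vanishing on one side of a non-characteristic $C^1$ hypersurface, vanishes near that hypersurface.

**Lemma 3.1.** *Use adapted coordinates. Let $O\supset V_-$ be open, and let $V'\subset V$ be an open neighborhood of $0$. Suppose that $F\in\mathcal D'((O\cup V')^2)$ vanishes on $O\times O$ and satisfies*
$$F(Pu,f)=F(f,P^tu)=0,\qquad u\in C_c^\infty(V'),\quad f\in C_c^\infty(O\cup V').$$
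*Then $F=0$ on $(O\cup V'')^2$ for some open neighborhood $V''\subset V'$ of $0$.*

*Proof.* Apply Holmgren's theorem to the paraboloids $x_n+|x'|^2=c$ with $c$ small. This gives a neighborhood $V''$ on which every solution of $Pw=0$ or $P^tw=0$ in $V'$ vanishes, provided that it vanishes for $x_n<0$.

Taking $w=F(\cdot,f)$ with $f\in C_c^\infty(O)$ shows that $F=0$ on $(O\cup V'')\times O$. Taking $w=F(f,\cdot)$ with $f\in C_c^\infty(O\cup V'')$ completes the proof. ∎

**Proposition 3.2.** *Let $q\in L^\infty(Z)$. Let $G,G':C_c^\infty(Z)\to L^2_{\rm loc}(Z)$ be linear maps with $GPu=u$ and $G'P^tu=u$ for all $u\in C_c^\infty(Z)$. Suppose that*
$$F(f,f')=\int_Zq\,Gf\,G'f'$$
*is well defined and separately continuous. If $F=0$ on $U\times U$ for an open set $U$, then $q=0$ a.e. on a saturated set containing $U$.*

*Proof.* By the kernel theorem, $F$ is a distribution. For test functions $u,v,f$,
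$$F(Pu,f)=\int q\,u\,G'f,\qquad F(f,P^tv)=\int q\,v\,Gf,\qquad F(Pu,P^tv)=\int q\,uv.\tag{3.3}$$
By Zorn's lemma, there is a maximal open set $O\supset U$ such that $F=0$ on $O\times O$. The last identity in (3.3) shows that $q=0$ on $O$.

Let $x_0$ be a point as in Definition 1.6, and take adapted coordinates there. Theorem 2.3, with $N=1$ and $B_1=1$, shows that $q=0$ on a neighborhood $V'$ of $x_0$. By (3.3) and Lemma 3.1, $F=0$ on $(O\cup V'')^2$. Maximality gives $x_0\in O$, so $O$ is saturated. ∎

### 3.3 Proofs of Theorem 1.1, Corollary 1.4 and Theorem 1.5

In Appendix A.2 we attach an open set $U$ to $M$ along $\Gamma$. This produces a manifold $Z=M^{\rm int}\cup\Gamma\cup U$ with forward and backward Green operators $G$ and $G'$.

*Proof of Theorem 1.1.* Extend $q$ by zero to $Z$. By Lemma A.2, the form in Proposition 3.2 vanishes on $U\times U$. So $q=0$ on a saturated set containing $U$, and this set contains $\mathcal E(\Gamma)$ by Lemma A.3. The density statement follows from the Hahn–Banach theorem. ∎

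*Proof of Corollary 1.4.* Let $G_M$ be the forward Dirichlet Green operator of $M$. On bounded time intervals, the energy inequality gives
$$\|G_Mw(t)\|_{L^2}\le C\int_{-\infty}^t\|w(t')\|_{L^2}\,dt'.$$
Hence $u_z=\sum_k(-zG_Mq)^kKf$ converges there for all $z\in\mathbb C$. Replacing $P$ by $P+zq$ changes $\langle\Lambda^\Gamma f,f'\rangle$ by $-z\int_M q\,u_zK'f'\,dV_g$. This is an entire function of $z$, with derivative $\langle\dot\Lambda_q^\Gamma f,f'\rangle$ at $0$. By Theorem 1.1, the derivatives for $q_1$ and $q_2$ differ for some $f,f'$. The two entire functions therefore agree only on a discrete set. ∎

*Proof of Theorem 1.5.* Let $q\in L^\infty(\Omega)$ annihilate the products. Proposition 3.2 applies with $G'=G$ and $p=\sum\langle X_j,\xi\rangle^2$. Thus $q=0$ on a saturated set $O\supset U$.

Suppose that an open ball in $O$ touches $\Omega\setminus O$ at a point. By saturation, every $X_j$ is tangent to the ball at that point. Bony's theorem [5, Thm. 2.1] says that a closed set with this property contains every integral curve of $X_j$ that meets it. By Chow's theorem, any two points of $\Omega$ are joined by a chain of such curves. Since $O$ is non-empty, $O=\Omega$. ∎

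## 4. Recovery of a metric perturbation

Now let $P=P^t=\Box_g$. We keep $Z,U,G,G'$ from Appendix A.2, extend $h$ by zero, and put
$$F(f,f')=\langle h,S(Gf,G'f')\rangle .$$
If $\dot\Lambda_h^\Gamma=0$, then $F=0$ on $U\times U$ by Lemma A.2.

For a distributional vector field $X$ on an open set $O\subset Z$, define
$$F_X(f,f')=-\langle X,\ f\,dG'f'+f'\,dGf\rangle,\qquad f,f'\in C_c^\infty(O).$$
Direct differentiation gives
$$2\nabla^jS_{jk}(u,v)=(\Box_gu)\,\partial_kv+(\Box_gv)\,\partial_ku.\tag{4.1}$$
Hence, for $u,f\in C_c^\infty(O)$,
$$\begin{aligned}(F-F_X)(\Box_gu,f)&=\langle h-\mathcal L_Xg,\ S(u,G'f)\rangle,\\ (F-F_X)(f,\Box_gu)&=\langle h-\mathcal L_Xg,\ S(Gf,u)\rangle.\end{aligned}\tag{4.2}$$

In adapted coordinates, $g=dx_n^2+g_{\alpha\beta}dx^\alpha dx^\beta$. The condition $(h-\mathcal L_Xg)(\partial_n,\cdot)=0$ then reads
$$2\partial_nX^n=h_{nn},\qquad \partial_nX^\alpha=g^{\alpha\beta}(h_{n\beta}-\partial_\beta X^n).\tag{4.3}$$
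This gauge and the first symbol computation below are familiar from boundary determination [19].

**Lemma 4.1.** *In adapted coordinates:*

1. *The family $S_{\alpha\beta}$, $\alpha\le\beta<n$, is independent.*
2. *The covectors $dGf(0)$, $f\in C_c^\infty(V_-)$, span $\mathbb C^n$.*

*Proof.* We have $g(\xi^+,\xi^-)=2$, so the symbol of $S_{\alpha\beta}$ at $(\xi^+,\xi^-)$ is $\omega_\alpha\omega_\beta-g_{\alpha\beta}$. Suppose that a symmetric matrix $k$ satisfies $k^{\alpha\beta}(\omega_\alpha\omega_\beta-g_{\alpha\beta})=0$ on $\Theta$. By homogeneity, the quadratic forms $k^{\alpha\beta}$ and $(\operatorname{tr}_gk)g^{\alpha\beta}$ agree on an open cone, and hence everywhere. Taking traces gives $(n-2)\operatorname{tr}_gk=0$. Since $n\ge3$, we get $k=0$. This proves 1.

The family $\partial_{x_1},\dots,\partial_{x_n}$ has symbols $i\omega_1,\dots,i\omega_{n-1},1$. It is independent because $\Theta=-\Theta$ and $\Theta$ spans $\mathbb R^{n-1}$. Suppose that $c\in\mathbb C^n$ annihilates all the covectors in 2. Then the distribution
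$$(f,f')\mapsto(c\cdot dGf(0))\,G'f'(0)$$
vanishes on $V_-\times V_-$. It satisfies (2.7) with $B_j=\partial_{x_j}$ and $q_j=c^j\delta_0$. Theorem 2.3 gives $c=0$. ∎

### 4.1 Proof of Theorem 1.2

Call a pair $(O,X)$ *admissible* if $h=\mathcal L_Xg$ on $O$ and $F=F_X$ on $O\times O$. The pair $(U,0)$ is admissible, and so is the union of any chain of admissible pairs ordered by extension. Let $(O,X)$ be a maximal admissible extension of $(U,0)$. We show that $O$ is saturated. Let $x_0$ be as in Definition 1.6, and take adapted coordinates there.

**Fixing the gauge.** Every distribution on the cube $V$ has a primitive in $x_n$, and two primitives differ by a distribution independent of $x_n$. Thus a primitive on $V_-$ extends to a primitive on $V$. The field $X$ solves the triangular system (4.3) on $V_-$, so $X|_{V_-}$ extends to a solution $X'$ on $V$. The tensor $h'=h-\mathcal L_{X'}g$ is supported in $\{x_n\ge0\}$ and has only tangential components.

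**Local vanishing.** The distribution $F-F_{X'}$ vanishes on $V_-\times V_-$. By (4.2),
$$(F-F_{X'})(\Box_gu,\Box_gv)=\langle h'^{\alpha\beta},S_{\alpha\beta}(u,v)\rangle,\qquad u,v\in C_c^\infty(V).$$
Theorem 2.3 and the first part of Lemma 4.1 show that $h'=0$ near $0$. By (4.2) and Lemma 3.1, there is a neighborhood $V'$ of $0$ such that $(V_-\cup V',X')$ is admissible.

**Gluing.** The set $O\cap V'$ may be larger than $V_-\cap V'$, so we must check that $X$ and $X'$ agree on it. Let $f\in C_c^\infty(V_-)$ and $f'\in C_c^\infty(O\cap V')$. Then $F_X(f,f')=F(f,f')=F_{X'}(f,f')$. Since $X=X'$ on the support of $f$, it follows that
$$\langle X-X',\ f'\,dGf\rangle=0.$$
By the second part of Lemma 4.1, we may shrink $V'$ so that $n$ of the forms $dGf$ are linearly independent throughout $V'$. Then $X=X'$ on $O\cap V'$.

The two fields therefore define a field $X''$ on $O\cup V'$ with $h=\mathcal L_{X''}g$. Moreover, $F=F_{X''}$ on $O\times O$. By (4.2) and Lemma 3.1, the pair $(O\cup V'',X'')$ is admissible for some smaller neighborhood $V''$ of $0$. Maximality gives $x_0\in O$. Thus $O$ is saturated, and $O\supset\mathcal E(\Gamma)\cup\Gamma$ by Lemma A.3.

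**Regularity.** The operator $X\mapsto\mathcal L_Xg$ has injective principal symbol, so $X$ is smooth in $O\cap M^{\rm int}$. Near a point of $\Gamma$, (4.3) holds in smooth boundary normal coordinates, and both $X$ and $h$ vanish for $x_n<0$. Integrating from $x_n=0$ shows that $X|_M$ is smooth up to $\Gamma$ and vanishes on $\Gamma$. ∎

### 4.2 Proof of Theorem 1.3

Let $X$ be smooth on $M$ with $X|_\Gamma=0$, and put $\kappa=g(X,\nu)$ on $\partial M$. Let $u=Kf$ and $v=K'f'$, with $f,f'\in C_c^\infty(\Gamma)$. On $\partial M\setminus\Gamma$, the gradients of $u$ and $v$ are normal. Hence (4.1) and the divergence theorem give
$$\int_M(\mathcal L_Xg)^{jk}S_{jk}(u,v)\,dV_g=\int_{\partial M}\kappa\,\partial_\nu u\,\partial_\nu v.\tag{4.4}$$
This proves the "if" direction.

Conversely, let $\dot\Lambda^\Gamma_h=0$, and let $X$ be given by Theorem 1.2. Integrating (4.3) outward from an interior parallel hypersurface shows that $X$ extends smoothly to all of $\partial M$. It remains to prove that $\kappa=0$.

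We first note that a smooth solution of $\Box_gw=0$ in $M$ with zero Cauchy data on $\Gamma$ is zero. Indeed, its extension by zero is a solution in $Z$. The complement of its support is saturated by Holmgren's theorem, and so it contains $M^{\rm int}$ by Lemma A.3.

Fix $v=K'f'$, and let $w$ be the solution with boundary value $\kappa\,\partial_\nu v$ that vanishes for $t\gg0$. Then $w|_\Gamma=0$. Green's formula and (4.4) give
$$\int_{\partial M}f\,\partial_\nu w=\int_{\partial M}\kappa\,\partial_\nu v\,\partial_\nu Kf=0,\qquad f\in C_c^\infty(\Gamma).$$
So $w=0$, and therefore $\kappa\,\partial_\nu K'f'=0$ for every $f'\in C_c^\infty(\Gamma)$.

Now let $k\in C_c^\infty(\{\kappa\ne0\})$. Then $Kk$ vanishes on $\Gamma$, and
$$\int_{\partial M} f'\,\partial_\nu Kk=\int_{\partial M} k\,\partial_\nu K'f'=0,\qquad f'\in C_c^\infty(\Gamma).$$
Thus $Kk=0$, so $k=0$. Hence $\{\kappa\ne0\}$ is empty. ∎

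## Appendix

### A.1 A fact about Laplace transforms

**Lemma A.1.** *If $w\in\mathcal E'(\mathbb R)$ and $\langle w,e^{-\lambda\,\cdot}\rangle=O(e^{-c\lambda})$ as $\lambda\to+\infty$, then $\operatorname{supp}w\subset[c,\infty)$.*

*Proof.* After a translation, $c=0$. The entire function $H(\lambda)=\langle w,e^{-\lambda\,\cdot}\rangle$ satisfies $|H(\lambda)|\le C(1+|\lambda|)^ke^{A|\operatorname{Re}\lambda|}$ for some $C,k,A$. The function $(1+\lambda)^{-k}H$ is bounded on the imaginary axis and on the positive real axis. By the Phragmén–Lindelöf principle in two quadrants, it is bounded for $\operatorname{Re}\lambda\ge0$. The Paley–Wiener–Schwartz theorem [14, Thm. 7.3.1] now gives $\operatorname{supp}w\subset[0,A]$. ∎

### A.2 The mixed problem and interior sources

We use the following result [15, Thm. 24.1.1]. Suppose that the boundary is timelike and that $t$ is a proper function with spacelike level sets. Let $s\ge0$. For a source in $H^s_{\rm loc}$ and Dirichlet data in $H^{s+1}_{\rm loc}$, both vanishing for $t<a$, there is a unique solution in $H^{s+1}_{\rm loc}$ vanishing for $t<a$. It depends continuously on the data. The same holds with time reversed.

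Take a two-sided collar of $\partial M_0$ with coordinates $(y,\tau)$, where $\tau\ge0$ in $M_0$. Let $b\ge0$ be a smooth function on $\partial M$ that is positive exactly on $\Gamma$, and put
$$\widetilde M=M\cup\{(t,y,\tau):-b(t,y)\le\tau\le0\}.$$
Using a partition of unity in $t$, we can make $b$ as small as we wish in the Whitney $C^1$ topology. Then $P$ is analytic near $\widetilde M$, the time slices are spacelike, and $\partial\widetilde M$ is timelike.

Set $Z=\widetilde M^{\rm int}$ and $U=Z\setminus M$, and note that $\partial M\setminus\Gamma\subset\partial\widetilde M$. Let $G$ be the forward Dirichlet Green operator of $P$ on $\widetilde M$, and let $G'$ be the backward one of $P^t$. They map $C_c^\infty(Z)$ continuously into $C^\infty(\widetilde M)$, and uniqueness gives $GPu=u=G'P^tu$ for $u\in C_c^\infty(Z)$. The supports of $Gf$ and $G'f'$ have compact intersection.

**Lemma A.2.** *Let $I(u,v)$ be either $\int_Mq\,uv\,dV_g$ or $\int_Mh^{jk}S_{jk}(u,v)\,dV_g$. If $I(K\phi,K'\phi')=0$ for all $\phi,\phi'\in C_c^\infty(\Gamma)$, then $I(Gf,G'f')=0$ for all $f,f'\in C_c^\infty(U)$.*

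*Proof.* The functions $Gf$ and $G'f'$ solve the homogeneous equations in $M$ and vanish on $\partial M\setminus\Gamma$. Choose $t_1<t_2$ such that $Gf=0$ for $t\le t_1$ and $G'f'=0$ for $t\ge t_2$. Multiply their traces on $\partial M$ by a compactly supported function of $t$ that equals $1$ near $[t_1,t_2]$. This gives $\phi,\phi'\in C_c^\infty(\partial M)$, vanishing outside $\Gamma$, with $I(Gf,G'f')=I(K\phi,K'\phi')$.

Such functions are $H^1$ limits of functions in $C_c^\infty(\Gamma)$ supported in a fixed compact set. To see this, compose their real and imaginary parts with smooth, uniformly Lipschitz functions that vanish near $0$ and whose derivatives tend to $1$ on $\mathbb R\setminus\{0\}$. The corresponding solutions converge in $H^1_{\rm loc}$, so we may pass to the limit in $I$. ∎

### A.3 Timelike envelopes

The next lemma is the usual deformation argument behind timelike tube theorems; compare [29, 30].

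**Lemma A.3.** *Every saturated set $O\subset Z$ containing $U$ contains $\Gamma$ and $\mathcal E(\Gamma)$.*

*Proof.* Taking $\rho=\tau$ in Definition 1.6 gives $\Gamma\subset O$. Let $(\gamma_s)$ be a family as in the definition of $\mathcal E(\Gamma)$, and write $\gamma_s(t)=(t,c_s(t))$ for $a_s\le t\le b_s$. Fix a Riemannian distance $d$ on $N_0$, and consider the tubes
$$C_s=\{(t,y):a_s\le t\le b_s,\ d(y,c_s(t))\le r_0\}.$$
By compactness, we can choose $r_0>0$, independent of $s$ and smaller than the injectivity radius along the curves, with three properties:

- each $C_s$ is a compact subset of $Z$;
- the two ends of $C_s$ lie in $O$;
- at each $(t,y)\in C_s$, the vector $\partial_t+w$ is timelike, where $w$ is the parallel transport of $\dot c_s(t)$ to $y$ along the shortest geodesic.

Suppose that $\gamma_s\subset O$ but $C_s\not\subset O$. Let $x_0$ minimize $d(y,c_s(t))$ on $C_s\setminus O$, with minimum $r>0$. Then $x_0$ is not on an end of the tube. Near $x_0$, the function $\rho=d(y,c_s(t))-r$ is smooth, $d\rho\ne0$, and $\{\rho<0\}\subset O$. By the first variation formula, $d\rho$ annihilates the timelike vector $\partial_t+w$, so $g(d\rho,d\rho)>0$. Saturation gives $x_0\in O$, a contradiction.

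Thus $\gamma_s\subset O$ implies $C_s\subset O$. The endpoints of all the curves form a compact subset of $O$. It follows that $\gamma_{s'}\subset O$ whenever $|s'-s|$ is smaller than a constant independent of $s$. Starting from $\gamma_0\subset\Gamma$, we reach $\gamma_1$ in finitely many steps. ∎

Finally, we verify examples (a) and (b). Given $(t_0,y_0)\in M^{\rm int}$, let $c:[0,L]\to M_0$ be a smooth path of $g_0$-speed at most one from a point of $\Gamma_0$ to $y_0$, with $c((0,L])\subset M_0^{\rm int}$. In case (a), for a point of the diamond, we can arrange $L<\min(t_0,T-t_0)$.

In both cases there is then an interval $[a,b]$ with $[a,b]\times\Gamma_0\subset\Gamma$ and a smooth function $\vartheta:[a,b]\to[0,L]$ satisfying
$$\vartheta(a)=\vartheta(b)=0,\qquad\vartheta(t_0)=L,\qquad|\vartheta'|<1.$$
The curves $\gamma_s(t)=(t,c(s\vartheta(t)))$ are timelike, and they show that $(t_0,y_0)\in\mathcal E(\Gamma)$. The optimality in (a) is finite speed of propagation.
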